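\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\setenumerate{label={(\alph*)}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\SO}{SO}
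\DeclareMathOperator{\Gal}{Gal}

\title{Companions of $\ell$-adic sheaves on normal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Deligne conjectured that an irreducible lisse $\ell$-adic sheaf with finite determinant on a normal variety over a finite field has $\ell'$-adic companions. Lefschetz theorems reduce the smooth case to curves, but smooth curves do not detect all the monodromy around a singular point. We prove that in odd characteristic the conjecture holds at every singular point up to semisimplification. We deduce the conjecture itself for Cohen--Macaulay varieties which are regular in codimension $2$, and for arbitrary normal varieties when all powers of Frobenius at the singular points have distinct eigenvalues. The main step is independence of $\ell$ for the characteristic polynomial of the monodromy around a loop of curves on which the sheaf is constant. The sheaf is not assumed to be of geometric origin.
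\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a connected normal variety over a finite field $\F_q$ of characteristic $p$, and let $\ell,\ell'$ be primes different from $p$. Let $\cF$ be an irreducible lisse $\Qb_\ell$-sheaf on $X$ whose determinant has finite order. Its Frobenius eigenvalues lie in $\Qb\subset\Qb_\ell$. Given an embedding $\sigma:\Qb\to\Qb_{\ell'}$, a \emph{$\sigma$-companion} of $\cF$ is a lisse $\Qb_{\ell'}$-sheaf whose Frobenius eigenvalues at every closed point are the images under $\sigma$ of those of $\cF$. Deligne conjectured that companions exist \cite[Conj.~1.2.10]{WeilII}.

This is a theorem of L.~Lafforgue \cite{Laf} for curves and of Drinfeld \cite{Dri} for smooth $X$. Thus $\cF$ has a $\sigma$-companion $\cF'$ on the smooth locus $U$ of $X$, and the problem is to understand $\cF'$ near a singular closed point $x$. Put $U_x:=U\times_X\Spec\cO^h_{X,x}$, and let $I_x$ be the kernel of $\pi_1(U_x)\to\pi_1(x)$. The conjecture says that $I_x$ acts trivially on $\cF'$ and that the resulting action of $\Frob_x$ has the expected eigenvalues. Our main result is that this is true after semisimplification.

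\begin{Theorem}\label{thm:main}
Assume $p\neq2$. Let $x\in X$ be any closed point, and let $g\in\pi_1(U_x)$ map to $\Frob_x^n$, $n\in\Z$. Then
\[\det(1-tg\mid\cF')=\sigma\det(1-t\Frob_x^n\mid\cF).\]
In particular, $I_x$ acts unipotently on $\cF'$.
\end{Theorem}

We are not able to exclude unipotent monodromy in general, so we do not prove the whole conjecture. We can exclude it under a condition either on the singularity or on the sheaf.

\begin{Theorem}\label{thm:deligne}
Assume $p\neq2$, and assume that each singular closed point $x$ satisfies one of the following conditions.
\begin{enumerate}
\item There is a prime $n$ such that $I_x$ has no quotient $\Z/n$.
\item For all $n\ge1$, the eigenvalues of $\Frob_x^n$ on $\cF$ are pairwise distinct.
\end{enumerate}
Then $\cF$ has a $\sigma$-companion on $X$, for every $\sigma$. Condition \emph{(a)} holds at all points if $X$ satisfies Serre's conditions $R_2$ and $S_3$.
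\end{Theorem}

Condition (a) also holds whenever $I_x$ has finite abelianization. Condition (b) allows arbitrary normal singularities.

The passage from curves to smooth varieties rests on Lefschetz theorems. The one for tame coverings is \cite[Prop.~C.2]{Dri}. Esnault and Kindler \cite{EK} extended it, and pointed to the lack of good models as the obstacle to going further. On normal varieties the method itself breaks down \cite[\S6]{Dri}. Zheng \cite{Zhe} proved the conjecture for coarse moduli spaces of smooth stacks, for instance for quotient singularities. The work closest to ours is that of D'Addezio \cite{DA}. He expressed the obstruction as a property of independence of $\ell$ for morphisms, and verified it in some cases, which gives the conjecture for certain singular varieties.

The difficulty is already visible for a surface singularity resolved by a cycle of curves. The companion is constant on each of these curves, but it may have monodromy around the cycle, and the Frobenius eigenvalues on the cycle say nothing about it. Theorem \ref{thm:main} follows from a general statement about such monodromy.

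Let $k:=\overline{\F}_q$, let $Y$ be a smooth connected quasi-projective variety over $\F_q$, and let $\cF$ be a lisse sheaf on $Y$. A \emph{constant chain} from $s\in Y(k)$ to $s'\in Y(k)$ consists of points $s=s_0,\dots,s_a=s'$ and of smooth connected curves $C_i\to Y_k$ on which $\cF$ is constant, with marked points over $s_{i-1}$ and $s_i$. Parallel transport gives an isomorphism $\cF_s\to\cF_{s'}$. Suppose that $s'=\Fr^n(s)$, where $\Fr$ is the Frobenius endomorphism of $Y_k$ and $n\ge0$. Composing with the Frobenius structure $\cF_{\Fr^n(s)}\to\cF_s$ we obtain an automorphism $\Phi(\cF)$ of $\cF_s$, which we say has \emph{degree} $n$. In the situation of the next theorem the companions of $\cF$ are constant on the same curves.

\begin{Theorem}\label{thm:loops}
Assume $p\ne2$. Let $\cF$ be irreducible with determinant of finite order, and let $\cF'$ be its $\sigma$-companion on $Y$. Then for every constant chain from $s$ to $\Fr^n(s)$, the polynomial $\det(1-t\Phi(\cF))$ has algebraic coefficients, and its image under $\sigma$ is $\det(1-t\Phi(\cF'))$.
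\end{Theorem}

Here is the idea. We define a ring $R$ of adeles which contains the traces in question. An element of $R$ close to $1$ is realized as an intersection number of cycle classes in a family with large orthogonal monodromy. Pfaffians of Frobenius show that it is a rational multiple of a square. The crucial point is that the square root again lies in $R$, so that the construction can be repeated indefinitely. This forces $R=\Q$.

That the characteristic polynomial of an isometry determines discriminants modulo squares is classical, see \cite{Zas} and, for Frobenius, \cite{EJ}. We compute monodromy groups by Katz's method of moments and Larsen's alternative \cite{Kat}. For sheaves of geometric origin, parallel transport along constant curves is an instance of Andr\'e's motivated correspondences \cite{And}. We do not use motives, as geometric origin is not known in dimension $>1$ \cite[\S1.3]{Dri}.

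Section \ref{sec:systems} introduces the numbers which generate $R$ and states their rationality (Theorem \ref{thm:rational}). Sections \ref{sec:surfaces}--\ref{sec:roots} construct the square roots, and Section \ref{sec:rational} proves rationality. We deduce Theorem \ref{thm:loops} in Section \ref{sec:loops}, and Theorems \ref{thm:main} and \ref{thm:deligne} in Section \ref{sec:deligne}. Section \ref{sec:comments} discusses what remains open.

\section{Compatible systems and bigons}\label{sec:systems}
From now on $p\neq2$, varieties are quasi-projective, and $\ell$ ranges over the primes different from $p$. For a lisse sheaf $V$ and a smooth connected $k$-variety $A$ mapping to its base, $H^0(A,V)$ is the space of geometric sections. If $V$ is only defined on a dense open subset of $A$, we take sections over that subset. We use the following results.

\begin{enumerate}[label=(F\arabic*)]
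\item\label{F1} An irreducible lisse sheaf with determinant of finite order on a smooth variety is pure of weight $0$. Its traces generate a number field, its Frobenius eigenvalues are units outside $p$, and it has an irreducible $\sigma$-companion for every $\sigma$. More generally, companions exist for any lisse sheaf on a smooth variety whose traces lie in a number field and whose eigenvalues are units outside $p$ (\cite{Laf}, \cite{Del12}, \cite[Thm.~1.1]{Dri}).
\item\label{F2} Let $V$ be lisse and pure of weight $0$ on a smooth geometrically connected variety $Y$. Then $V$ is geometrically semisimple, and the mean of its traces over $Y(\F_{q^n})$ is $\tr(\Frob^n\mid H^0(Y_k,V))+O(q^{-n/2})$ (\cite[3.3.1, 3.4.1]{WeilII}). Hence the traces determine the dimension of $H^0(Y_k,V)$ and the eigenvalues of Frobenius on it.
\item\label{F3} Intermediate extensions of compatible pure sheaves have compatible traces (Gabber, \cite[Thm.~3]{Fuj}).
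\end{enumerate}

\begin{Definition}
Let $S$ be a smooth connected $k$-variety. A \emph{system} $V$ on $S$ consists of lisse $\Qb_\ell$-sheaves $V_\ell$ on a model of $S$ over some $\F_q$, one for each $\ell$, such that
\begin{enumerate}[label=(\roman*)]
\item $V_\ell$ is pure of weight $0$ and carries a nondegenerate symmetric bilinear form;
\item the Frobenius traces of $V_\ell$, over all finite extensions of $\F_q$, are rational and independent of $\ell$.
\end{enumerate}
\end{Definition}
We enlarge $q$ whenever necessary, and a statement about $V$ refers to every $V_\ell$. Systems are stable under pullback, tensor product and finite \'etale direct image. By \ref{F2}, the dimension of $H^0(A,V)$ is independent of $\ell$, and the form is nondegenerate on this space.

\begin{Definition}
A \emph{bigon} consists of a system $V$ on $S$, of morphisms $A\to S\leftarrow C$ from smooth connected varieties, and of points $x_0,x_1\in A$ and $y_0,y_1\in C$, such that
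\begin{enumerate}[label=(\roman*)]
\item $x_i$ and $y_i$ have the same image in $S$, for $i=0,1$;
\item $H^0(A,V)$ is a line, say spanned by $v$;
\item $V$ is constant on $C$.
\end{enumerate}
Let $T$ be the parallel transport along $C$ from $y_0$ to $y_1$. The \emph{value} of the bigon is the family $w=(w_\ell)_\ell$ given by
\[w=\ip{Tv(x_0)}{v(x_1)}/\ip vv.\]
It is \emph{adelic} if $w_\ell$ is integral for almost all $\ell$.
\end{Definition}

For a finite group $\Gamma$, let $E_\Gamma$ be the open subset of the regular representation $\mathbb A^\Gamma$ on which $\Gamma$ acts freely.

\begin{Remark}\label{rem:bigon}
(a) One has $w_\ell\in\Q_\ell$. Indeed, $\ip{-}{v}/\ip vv$ is the only section of $V^\vee$ over $A$ with value $1$ on $v$. So $w_\ell$ depends only on the geometric isomorphism class of $V_\ell$. By Chebotarev's theorem and \ref{F2}, this class is fixed by $\Gal(\Qb_\ell/\Q_\ell)$.

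(b) We may assume that $A$ and $C$ are curves, with $x_0\ne x_1$ and $y_0\neq y_1$. To separate the points, multiply by $\mathbb A^1$. Then replace $A$ by a curve through $x_0,x_1$ on which $V_2$ has the same monodromy group. Such a curve exists by Bertini's theorem, as that group has open Frattini subgroup. By \ref{F2}, condition (ii) is preserved for all $\ell$. For $C$ take any smooth connected curve through $y_0,y_1$.

(c) Suppose that $V$ is an external product of families with rational traces independent of $\ell$. Let $\pi$ be a permutation of identical factors which preserves the form. We may then allow the image of $y_1$ to be $\pi$ applied to the image of $x_1$, and use $\pi$ to identify the two stalks. The number obtained is still the value of a bigon. Namely, for $\Gamma=\langle\pi\rangle$, the system $V$ descends to $(S\times E_\Gamma)/\Gamma$, where its traces are products of traces of the factors. Take $A\times E_\Gamma$ and $C\times E_\Gamma$, with the points $(x_0,e),(x_1,e),(y_0,e),(y_1,\pi e)$.
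\end{Remark}

The results of the introduction are consequences of the following theorem.

\begin{Theorem}\label{thm:rational}
If the value $w$ of a bigon is adelic, then $w_\ell$ is a rational number independent of $\ell$.
\end{Theorem}

\section{Some facts about systems on surfaces}\label{sec:surfaces}
Fix a line $\Lambda\subset\PP^2$ and a point $o\in\Lambda$. On the blow-up of $\PP^2$ at $o$, let $e$ be the exceptional curve and $\nu$ the point where it meets the strict transform of $\Lambda$.

\begin{Definition}
A \emph{plane system} is a system $V$ on an open neighborhood of $\nu$ such that $H^0(\Lambda,V)$ is a line. If $v$ spans this line and $P$ is the orthogonal projection of $V_\nu$ onto $H^0(e,V)$, we put $\mu(V):=\ip{Pv}{Pv}/\ip vv$.
\end{Definition}

\begin{Lemma}\label{lem:plane}
Let $w$ be the value of a bigon and $\varepsilon=\pm1$. There are $\rho\in\Q_{>0}$ and a plane system with $\mu=\rho(1+\varepsilon w)$.
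\end{Lemma}
\begin{proof}
Take $A,C$ as in Remark \ref{rem:bigon}(b) and glue $x_i$ to $y_i$. This gives a curve with two nodes, mapping to $S$. Embed an affine neighborhood of the nodes in some $S\times\mathbb A^N$, over $S$. As nodes have embedding dimension $2$, this curve lies on a surface which is smooth at both nodes. Let $\Sigma$ be a smooth projective model of the surface, unchanged near the nodes. After blowing up, the closures of $A$ and $C$ meet only at the two nodes. The system $V$ pulls back to an open subset $\Sigma^\circ$ containing them.

Choose general sections $s_0,s_1,s_2$ of a high power of an ample line bundle, subject to $\operatorname{div}s_1=A+A'$ and $\operatorname{div}s_2=C+C'$. By Bertini's theorem, $A'$ and $C'$ are irreducible, and the two divisors meet transversally, at smooth points of both which lie in $\Sigma^\circ$. Thus $\psi=(s_0:s_1:s_2):\Sigma\to\PP^2$ is finite, and \'etale over $(1:0:0)$. Identify a neighborhood of this point with a neighborhood of $\nu$, so that the lines $s_1=0$ and $s_2=0$ become $\Lambda$ and $e$.

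By the Chinese remainder theorem there is a rational function $h$ on $\Sigma$, invertible on $\psi^{-1}(\nu)$, with the following properties: $h|_A=1$; $h|_C=\gamma^2$ with $\gamma(y_0)=1$ and $\gamma(y_1)=\varepsilon$; and $h|_{A'}$, $h|_{C'}$ each have a simple zero in $\Sigma^\circ$. Let $L$ be the quadratic Kummer sheaf of $h$. Then $V\otimes L$ has no sections over $A'$ or $C'$, so $\psi_*(V\otimes L)$ is a plane system. Its sections over $e$ are the sections of the constant sheaf $V\otimes L$ over $C$.

Let $d_A,d_C$ be the numbers of points of $A,C$ over $\nu$, and normalize $\ip vv=1$ on $A$. In the direct image, $v$ has square length $d_A$. Since only the two nodes lie on both curves, $Pv$ is the section over $C$ whose value at $y_1$ is $(\varepsilon Tv(x_0)+v(x_1))/d_C$. Hence $\mu=2(1+\varepsilon w)/(d_Ad_C)$.
\end{proof}

Let $j:U\hookrightarrow S$ be a dense open subset of a smooth surface, let $V$ be a system on $U$, and let $A\subset S$ be a smooth curve meeting $U$. We say that $A$ is \emph{clean} at $z\in A$ if, for all $\ell$, the stalk $(j_*V)_z$ equals the stalk at $z$ of the direct image of $V|_{A\cap U}$ to $A$. This is automatic for $z\in U$.

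\begin{Lemma}\label{lem:clean}
Blow up $z$, then the point over $z$ of the strict transform of $A$, and so on. After sufficiently many steps the strict transform is clean at the point over $z$.
\end{Lemma}
\begin{proof}
Let $U'\to U$ be a connected finite \'etale covering on which $V_2$ has pro-$2$ monodromy. On any curve mapping to $U'$, the sheaf $V_2$ is tame, hence so is every $V_\ell$ \cite[Thm.~9.8]{Del73}. By \cite[Thm.~1.1]{KS}, every $V_\ell$ is tame at all divisorial valuations of $U'$.

Choose coordinates $s,t$ at $z$ with $A=\{t=0\}$. The function field of $U'$ is generated by a root of a monic polynomial $P\in\cO_{S,z}[X]$ whose discriminant is nonzero on $A$. Let $\delta$ be a multiple of the discriminant which vanishes on $S\setminus U$ but not on $A$. After $n$ steps we have coordinates $s$ and $t'=t/s^n$. Write $k\{s,t'\}$ for the henselian local ring, and let $\cO$ be the normalization of $k\{s\}$ in the splitting field of $P(s,0,X)$.

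For $n>2\operatorname{ord}_s\delta(s,0)$, the function $\delta$ is a power of $s$ times a unit. As $P\equiv P(s,0,X)$ modulo $s^n$, Newton's lemma shows that $P$ splits over $\cO\{t'\}$. So $V_\ell$ is lisse and tame on $\Spec\cO\{t'\}[1/s]$. By Abhyankar's lemma it is a pullback from $\Spec\cO[1/s]$. Hence the monodromy of $V_\ell$ on $\Spec k\{s,t'\}[1/s]$ factors through $\pi_1(\Spec k\{s\}[1/s])$, and it does not shrink on the section $t'=0$.
\end{proof}

For a plane system $V$, let $\kappa(V)$ be a number of such blow-ups sufficient to make $\Lambda$ and $e$ clean everywhere. By a \emph{plane monomial} we mean a nonempty formal product $m=\prod_i\mu(V_i)$. We write $m$ also for its value, and we put $c(m):=7+\sum_i\kappa(V_i)$.

\begin{Proposition}\label{prop:surface}
Let $m_1,\dots,m_J$ be plane monomials, put $c_j:=c(m_j)$, and let $c\geq8+\sum_jc_j$ be an integer. There are a smooth projective surface $S$, a geometrically irreducible system $V$ on a dense open $U\subset S$, and a strict normal crossings divisor $\cA=X_0+X_1+X_2+\sum_je_j$ of rational curves, with the following properties.
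\begin{enumerate}
\item The curve $X_0$ meets each of $X_1,e_1,\dots,e_J$ in one point, which lies in $U$. There are no other nodes.
\item Every component of $\cA$ meets $U$ and is clean everywhere.
\item $H^0(X_i,V)$ is spanned by a unit vector $v_i$. One has $v_0=v_1$ at $X_0\cap X_1$, and the orthogonal projection of $v_0$ onto $H^0(e_j,V)$ has square length $m_j$.
\item For a component $A$, let $d_A$ be one plus the number of nodes on $A$. Then $A^2<-d_A$, and there is a divisor $D$ with $D\cdot A=d_A$ for all $A$. The integer $2d_A-A^2$ equals $c$ for $A=X_0$ and $c_j$ for $A=e_j$.
\end{enumerate}
\end{Proposition}
\begin{proof}
We begin with an observation. Consider semisimple lisse sheaves on open subsets of $\PP^1_k$ with pairwise disjoint complements. Then the sections of their tensor product are the tensor product of their sections. Indeed, a common constituent of the dual of the first sheaf and of the product of the others is unramified everywhere, hence constant.

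Write $m_j=\prod_{i\in K_j}\mu(V_i)$, with disjoint index sets $K_j$. Choose distinct points $x_1,\dots,x_J\in\Lambda$. For $i\in K_j$ choose a general $g_i\in\mathrm{PGL}_3(k)$ which preserves $\Lambda$ and maps $x_j$ to $o$. Put $V:=\bigotimes_ig_i^*V_i$. The factors have pairwise disjoint singular sets on $\Lambda$, and also on the exceptional curve over each $x_j$. The factors with $i\notin K_j$ are lisse at $x_j$, hence constant on that exceptional curve. By the observation, $H^0(\Lambda,V)$ is spanned by a unit vector $v$, and the projection of $v$ onto the sections over the exceptional curve has square length $m_j$.

Let $q_1,q_2$ be general quadratic forms whose restrictions to $\Lambda$ are squares $l_1^2,l_2^2$. The surface $z_1^2=q_1$, $z_2^2=q_2$ is a smooth covering of $\PP^2$ of degree $4$. Over $\Lambda$ it contains the four $(-1)$-curves $z_1=\pm l_1$, $z_2=\pm l_2$. Let $X_0,X_1,X_2$ be those with signs $(+,+)$, $(+,-)$, $(-,+)$. Then $X_1$ and $X_2$ are disjoint, and each meets $X_0$ once, at a point where $V$ is lisse. The covering is \'etale at all other points of $X_0$. Pull $V$ back, and blow up as follows.
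\begin{itemize}
\item Blow up $X_0\cap X_2$ and the points of $X_0$ over the $x_j$. Call the exceptional curves over the latter points $e_j$.
\item Make all components clean by Lemma \ref{lem:clean}. At each point of $X_0$ or $e_j$ at most one factor of $V$ is singular. So this takes at most $c_j-7$ blow-ups on $e_j$, and at most $\sum_j(c_j-7)$ on $X_0$.
\item Blow up general points of $e_j$ and $X_0$ until $e_j^2=6-c_j$ and $X_0^2=3J+6-c$. This is possible by the bounds just given.
\item Blow up $d_A$ general points on each component $A$, and let $D$ be the sum of these last exceptional curves.
\end{itemize}
As $d_{e_j}=2$ and $d_{X_0}=J+2$, properties (a)--(d) hold.

It remains to make $V$ irreducible. Exactly one geometrically irreducible summand $V'_\ell$ of $V_\ell$ has sections over $X_0$, and it has multiplicity one. It is therefore stable under Frobenius and nondegenerate for the form. By \ref{F1} and \ref{F2}, every $\ell'$-adic companion of $V'_\ell$ is a constituent of $V_{\ell'}$ with sections over $X_0$, hence is $V'_{\ell'}$. So the traces of $V'_\ell$ are rational and independent of $\ell$. The summand $V'$ contains $v_0,v_1,v_2$, and replacing $V$ by $V'$ preserves (a)--(d).
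\end{proof}

\section{Quadratic twists}\label{sec:twists}
We keep the notation of Proposition \ref{prop:surface}, and put $M_A:=H^0(A,V)$ for a component $A$ of $\cA$.

\begin{Lemma}\label{lem:bundle}
There is an ample line bundle $\cL$ with $\cL\cdot A=d_A$ for all $A$, such that $\cL^2$ and $\cL^2(-\cA)$ are globally generated, $H^1(S,\cL^2(-\cA))=0$, and the sections of $\cL^2(-\cA)$ restrict onto every subscheme of $S\setminus\cA$ of length $\le14$.
\end{Lemma}
\begin{proof}
The divisor $\cA$ is a union of two trees of rational curves, and $\cA\cdot A<0$ for all $A$. By \cite[Thm.~3]{Art66} and \cite[Thm.~2.3]{Art62}, it is contracted by a morphism $\pi:S\to\bar S$ to a projective surface with rational singularities. The divisors $D$ and $2D-\cA$ have positive degree on each $A$. So their line bundles are $\pi$-ample, $\pi$-generated, and killed by $R^1\pi_*$ \cite[Thm.~12.1]{Lip}. Twist $\cO(D)$ by a high power of an ample line bundle on $\bar S$.
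\end{proof}

Fix $g\in H^0(\cA,\cL)$ with simple zeros, all in $U$ and away from the nodes. For a set $I$ of components of $\cA$, let $\Theta_I$ be the affine space of those $f\in\Theta:=H^0(S,\cL^2)$ which equal $g^2$ on every $A\in I$. All these spaces contain $\Theta_\cA$, which is nonempty by Lemma \ref{lem:bundle}. Put $K:=j_{!*}(V[2])[-2]$. Then $\mathcal H^0K=j_*V$, the sheaf $\mathcal H^1K$ has finite support, and $\mathcal H^iK$ has weights $\le i$. By \ref{F3}, the trace function $t$ of $K$ is rational and independent of $\ell$. We write $\chi$ for the quadratic character of a finite field $\F_Q$, with $\chi(0)=0$.

\begin{Proposition}\label{prop:H}
There are an open subset $B\subset\Theta$ meeting $\Theta_\cA$ and a system $H$ on $B$, whose trace at $f\in B(\F_Q)$ is
\begin{equation}\label{eq:trace}
Q^{-1}\sum_{x\in S(\F_Q)}t(x)\chi(f(x)).
\end{equation}
Over $B_I:=B\cap\Theta_I$ there are Frobenius equivariant maps $\cl_A:M_A\to H$ for $A\in I$, compatible with enlarging $I$, such that
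\begin{equation}\label{eq:gram}
\ip{\cl_Am}{\cl_{A'}m'}=
\begin{cases}(A^2-2d_A)\ip m{m'}&\text{if }A=A',\\
\ip{m(z)}{m'(z)}&\text{if }A\cap A'=\{z\},\\
0&\text{if }A\cap A'=\emptyset.\end{cases}
\end{equation}
\end{Proposition}
\begin{proof}
Let $\tilde S$ be the variety of triples $(x,f,y)$ with $x\in S$, $f\in\Theta$, $y\in\cL_x$ and $y^2=f(x)$. It is smooth over $S$, and $\rho:\tilde S\to\Theta$ is projective. Let $\tilde K$ be the pullback of $K$, and let $P$ be the part of $R\rho_*\tilde K(1)$ on which $y\mapsto-y$ acts by $-1$. The complex $P$ is pure of weight $-2$ and has trace function \eqref{eq:trace}. Its stalk at $f\ne0$ is the compactly supported cohomology of a twist of $K$ on the affine surface $\{f\neq0\}$. By Artin's vanishing theorem it lies in degrees $\ge2$.

Let $SS\subset T^*S$ be the singular support of the reduction of an integral model of $K_2$. It is closed and conical of dimension $2$ \cite{Bei}. It contains the zero section, and equals it over $U$. Let $B$ be the open set of those $f$ with $df(x)\notin SS$ at every zero $x$ of $f$. A general $f\in\Theta_\cA$ lies in $B$. Outside $\cA$ this follows from a dimension count, as $1$-jets can be prescribed there. On $\cA$ we only need $df\neq0$ at the zeros of $g$, which holds as $\cL^2(-\cA)$ is globally generated.

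Over $B$ the map $\rho$ is smooth, and its fibers $\tilde S_f\to S$ are transversal to $SS$. So $\rho$ is locally acyclic for $\tilde K_2$, and $P_2|_B$ has lisse cohomology sheaves. For every $\ell$, the form on $V$ extends to a symmetric self-duality $K\otimes K\to\Qb_\ell$. By Verdier duality, cup product makes $P_\ell[2]|_B$ self-dual. It follows that $P_2|_B=H_2[-2]$, with $H_2$ lisse and pure of weight $0$.

Now let $\ell$ be arbitrary. The Frobenius eigenvalues of $H_2$ occur in $P_\ell$, so they are $\ell$-adic units. By \ref{F1}, $H_2$ has a lisse $\ell$-adic companion. By Chebotarev's theorem this companion has the same class as $P_\ell|_B$ in the Grothendieck group. The perverse cohomology sheaves of $P_\ell$ have pairwise different weights \cite[5.4.4]{BBD}, so their classes do not cancel. Hence only one of them is nonzero on $B$, and all its constituents are lisse. Thus $P_\ell|_B=H_\ell[-2]$ with $H_\ell$ lisse. We equip $H$ with one half of the cup product, and obtain a system.

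For $f\in B_I$ and $A\in I$, the inverse image of $A$ in $\tilde S_f$ consists of the curves $A^\pm=\{y=\pm g\}$. They meet transversally in $d_A$ points, so $(A^\pm)^2=A^2-d_A$. As $A$ is clean, $M_A=H^0(A,K|_A)$. We can therefore multiply $m\in M_A$ with the cycle classes $[A^\pm]\in H^2_{A^\pm}(\tilde S_f,\Qb_\ell(1))$, and this can be done in the family over $B_I$. Put $\cl_Am:=m[A^+]-m[A^-]$. The cup product of two classes of the form $m[A^\pm]$ is the intersection number of the curves times the pairing of the sections. Over a node of $\cA$ only curves of equal sign meet. This gives \eqref{eq:gram}.
\end{proof}

\begin{Proposition}\label{prop:monodromy}
Assume that $\bigoplus_{A\in I}M_A\to H|_{B_I}$ is injective, with image $N_I$. Then $N_I$ is nondegenerate, $N_I^\perp$ has rank $\geq2$, and the geometric monodromy group of $N_I^\perp$ contains $\SO(N_I^\perp)$.
\end{Proposition}
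\begin{proof}
Put $U^\circ:=U\setminus\cA$ and $\xi(f):=Q^{-1}\sum_{x\in U^\circ(\F_Q)}t(x)\chi(f(x))$. We first compare $\xi$ with \eqref{eq:trace}. A finite set of points contributes $O(Q^{-1/2})$ to \eqref{eq:trace}. A component $A\in I$ contributes $\tr(\Frob\mid M_A)+O(Q^{-1/2})$, by \ref{F2}. Let $\Gamma$ be any other curve in $S\setminus U^\circ$. A general $f\in\Theta_I$ has a simple zero at a smooth point of $\Gamma$ near which $K|_\Gamma$ is lisse. This follows from Lemma \ref{lem:bundle}, and for $\Gamma\subset\cA$ from the fact that $f|_\Gamma$ has degree $2d_\Gamma$ and is prescribed at fewer than $d_\Gamma$ points. The twist of $K|_\Gamma$ by $f$ then has no coinvariants, so $\Gamma$ contributes $O(Q^{-1/2})$. Betti numbers are bounded in the family, so these estimates are uniform. Thus, on a dense open $B^\circ\subset B_I$, the sheaf $\mathcal N:=H/N_I$ has trace $\xi(f)+O(Q^{-1/2})$.

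Let $f$ be uniformly distributed in $\Theta_I(\F_Q)$. By Lemma \ref{lem:bundle}, any $14$ of the variables $\chi(f(x))$, $x\in U^\circ(\F_Q)$, are independent. They are symmetric, with variance $1-Q^{-1}$. On $U^\circ$ the function $t$ is bounded, and $Q^{-2}\sum t(x)^2\to1$ as $V$ is geometrically irreducible. Expanding, we see that the mean of $\xi^{2i}$ tends to $1\cdot3\cdots(2i-1)$ for $i\le7$. By H\"older's inequality, for $i\le6$ the same holds for the mean over $B^\circ(\F_Q)$. So the first six even moments of the trace of $\mathcal N$ tend to
\begin{equation}\label{eq:moments}1,\ 3,\ 15,\ 105,\ 945,\ 10395.\end{equation}

By \ref{F2}, the first two values show that $\mathcal N$ is geometrically irreducible of rank $\geq2$. So $N_I=H^0(B_I,H)$ is nondegenerate, and $\mathcal N\cong N_I^\perp$. The second value also shows that the three standard summands of $\mathcal N\otimes\mathcal N$ are geometrically irreducible. One of them is $\bigwedge^2\mathcal N=\mathfrak{so}(\mathcal N)$. So the geometric monodromy group contains $\SO(\mathcal N)$ or is finite.

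If it is finite, then so is the arithmetic monodromy group, since the centralizer of an irreducible subgroup of the orthogonal group is $\{\pm1\}$. The traces of $\mathcal N$ are then algebraic integers, and they are rational. But the polynomial
\[\prod_{a=0}^5(X^2-a^2)=X^{12}-55X^{10}+1023X^8-7645X^6+21076X^4-14400X^2\]
is nonnegative on $\Z$, while by \eqref{eq:moments} its mean on the traces tends to $-12$.
\end{proof}

\section{Square roots}\label{sec:roots}
\begin{Proposition}\label{prop:root}
Let $m_j,c_j,c$ be as in Proposition \ref{prop:surface}, and put $x:=\sum_jm_j/c_j$. There is a bigon with adelic value $w$ such that $w^2(c-x)$ is a positive rational number independent of $\ell$.
\end{Proposition}
\begin{proof}
\emph{Two lines.} Let $I$ be $\{e_1,\dots,e_J\}$ or $\{e_1,\dots,e_J,X_2\}$. In both cases $\bigoplus_{A\in I}M_A$ embeds as a nondegenerate subsheaf $N_I$, by \eqref{eq:gram}. As $M_{X_2}$ is a line, we can choose $I$ such that $H':=N_I^\perp$ has odd rank $2n+1$. By \ref{F2}, $H'$ is a system on $B_I$. For $i=0,1$, let $u_i'$ be the projection of $\cl_{X_i}v_i$ to $H'$. It is a section over $B_{I\cup\{X_i\}}$. At a point of $B_\cA$, formula \eqref{eq:gram} gives
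\[\ip{u'_0}{u'_0}=-(c-x),\qquad\ip{u'_0}{u'_1}=1,\qquad\ip{u'_1}{u'_1}=-c',\]
where $c'=2d_{X_1}-X_1^2>0$. In particular $u_i'\ne0$. So Proposition \ref{prop:monodromy} applies to $I$ and to $I\cup\{X_i\}$. It shows that $n\geq1$ and that $u_i'$ is not isotropic. Rescale $u_i'$ to a unit vector $u_i$. Then
\begin{equation}\label{eq:angle}\ip{u_0}{u_1}^2=\frac1{c'(c-x)}.\end{equation}

The quadratic character $\det H'$ does not depend on $\ell$. Let $B'$ be a connected component of the covering of $B_I$ which trivializes it, and let $b\in B'$ lie over $B_\cA$. Let $B_i'$ be the component through $b$ of the inverse image of $B_{I\cup\{X_i\}}$. After enlarging $q$, the geometric and the arithmetic monodromy groups of $H'$ are $\SO(H')$ on $B'$, and $\SO(u_i^\perp)$ on $B'_i$. By Deligne's equidistribution theorem \cite[3.5.3]{WeilII}, for $q$ large there are points $b_i\in B_i'(\F_q)$ whose Frobenius elements $g_i$ have no eigenvalue $\pm1$ on $u_i^\perp$. The numbers
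\[r_i:=\det(g_i-g_i^{-1}\mid u_i^\perp)\]
are rational and independent of $\ell$. They are positive, as the eigenvalues of $g_i$ come in complex conjugate pairs of absolute value $1$.

The projector onto the line of $u_i$ is a polynomial in $g_i$, with rational coefficients independent of $\ell$. Transport $g_i$ to $b$ along a path in $B'_i$. Then $g_0,g_1$ lie in a compact group, so words in them have integral traces. The number \eqref{eq:angle} is the trace of the product of the two projectors. Hence it is integral for almost all $\ell$.

\emph{The Pfaffian.} Put $W:=\bigwedge^nH'$, and let $\omega$ be a volume form of length $1$ on $H'$ over $B'$. Using the forms, we regard $(u,\alpha,\beta)\mapsto\omega(u\wedge\alpha\wedge\beta)$ as a section $\Delta$ of $H'\otimes W\otimes W$. Its square length is $(2n+1)\binom{2n}n$. For a unit vector $u$ and $h\in\SO(u^\perp)$, regard $\bigwedge^nh$ as an element of $W\otimes W$, and put $\tau(u,h):=\ip{\Delta}{u\otimes\bigwedge^nh}$. We claim that
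\begin{equation}\label{eq:pf}\tau(u,h)^2=\det(h-h^{-1}\mid u^\perp).\end{equation}
By density we may assume that $h$ is diagonal in a hyperbolic basis $a_1,a_1^*,\dots,a_n,a_n^*$ of $u^\perp$, with eigenvalues $z_i^{\pm1}$. The only basis vectors of $W$ which contribute to $\tau$ are those containing exactly one vector of each pair $a_i,a_i^*$. Summing over them gives
\[\tau(u,h)=\pm\,\omega(u\wedge a_1\wedge a_1^*\wedge\dots\wedge a_n\wedge a_n^*)\prod_i(z_i-z_i^{-1}).\]
The first factor has square $(-1)^n$, which proves \eqref{eq:pf}.

\emph{The bigon.} On $B'^3\times B'\times B'\times B'^2$ consider the system
\[(H'\boxtimes W\boxtimes W)\boxtimes H'\boxtimes H'\boxtimes(W\boxtimes W).\]
Let $A$ be the product of the diagonal in $B'^3$, of $B_0'$, of $B'_1$, and of the graph of $\Fr$ in $B'^2$. Over these four factors we have the sections $\Delta$, $u_0$, $u_1$, and the Frobenius structure $\varphi$ of $W$. Each of them spans the space of sections over its factor. For $\varphi$ this holds as $W$ is an irreducible representation of $\SO(2n+1)$. For $\Delta$ it holds as $W\cong\bigwedge^{n+1}H'$ occurs exactly once in $H'\otimes W$. So $H^0(A,-)$ is a line. Define $x_0,x_1\in A$ by
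\[\begin{array}{c|cccc}&\Delta&u_0&u_1&\varphi\\\hline
x_0&b_0&b&b_1&b_1\\ x_1&b_1&b_0&b&b_0\end{array}\]
The images of $x_0$ and $x_1$ differ by a cyclic permutation of the three factors $H'$, together with the exchange of the two pairs of factors $W$. Take for $C$ a point and apply Remark \ref{rem:bigon}(c). The pairing splits into contributions at $b_0$, $b$ and $b_1$, and the value of the bigon is
\[w=\pm\frac{\tau(u_0,g_0)\,\ip{u_0}{u_1}\,\tau(u_1,g_1)}{\ip\Delta\Delta\,\operatorname{rank}W}.\]
By \eqref{eq:pf}, $w^2$ is a positive rational multiple of \eqref{eq:angle}. So $w$ is adelic, and $w^2(c-x)\in\Q_{>0}$.
\end{proof}

\section{Proof of Theorem \ref{thm:rational}}\label{sec:rational}
Let $\mathbf A$ be the restricted product of the fields $\Q_\ell$, $\ell\ne p$. Let $R\subset\mathbf A$ be the $\Q$-algebra generated by all adelic values of bigons. We have to show that $R=\Q$. Put
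\[R^\circ:=\{ry^2\mid r\in\Q_{>0},\ y\in R^\times\}.\]
This is a subgroup of $R^\times$.

\begin{Lemma}\label{lem:norm}
There is a submultiplicative seminorm on $R$, homogeneous for the usual absolute value of $\Q$, such that $\|x\|<1$ implies $1-x\in R^\circ$.
\end{Lemma}
\begin{proof}
Consider finitely many plane monomials $m$ with values in $R$, and rational numbers $a_m\geq0$. We claim that
\begin{equation}\label{eq:cone}\sum a_mc(m)^2<1\quad\Longrightarrow\quad1-\sum a_mm\in R^\circ.\end{equation}
Let $c$ be a large common denominator of the $a_m$, and list each $m$ exactly $ca_mc(m)$ times. The inequality of Proposition \ref{prop:surface} holds for this list, and Proposition \ref{prop:root} gives $w\in R$ with $w^2(1-\sum a_mm)\in\Q_{>0}$. Then $w\in R^\times$, and \eqref{eq:cone} follows.

For each generator $w$ of $R$, choose by Lemma \ref{lem:plane} plane systems $V_\pm$ with $\mu(V_\pm)=\rho_\pm(1\pm w)$. Choose $C(w)\geq\max_\pm\rho_\pm^{-1}(7+\kappa(V_\pm))^2$. For a formal monomial $M=w_1\cdots w_d$ put $C(M):=\prod C(w_i)$. Let $\|x\|$ be the infimum of $|a_0|+\sum|a_M|C(M)$ over all expressions $x=a_0+\sum a_MM$, where the $M$ have positive degree. This is a submultiplicative seminorm.

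Take an expression of $x$ for which this sum is $<1$. Then
\[1-x=s-\sum|a_M|\,(1+\operatorname{sgn}(a_M)M),\qquad s:=1-a_0+\sum|a_M|,\]
and $s>\sum|a_M|C(M)$. Moreover
\[1\pm w_1\cdots w_d=2^{1-d}\sum_{\varepsilon_1\cdots\varepsilon_d=\pm1}\ \prod_i(1+\varepsilon_iw_i).\]
This writes $1\pm M$ as a nonnegative combination $\sum a_mm$ of plane monomials with $\sum a_mc(m)^2\le C(M)$. So \eqref{eq:cone} applies to $(1-x)/s$.
\end{proof}

The completion $\hat R$ is a commutative real Banach algebra. Let $\Omega$ be the compact space of its $\mathbb R$-algebra homomorphisms to $\mathbb C$. By Gelfand's theorem, an element on which no $\omega\in\Omega$ vanishes is invertible in $\hat R$.

\begin{Lemma}\label{lem:spectrum}
Let $x\in R$. If $\omega(x)\notin(-\infty,0]$ for all $\omega\in\Omega$, then $x\in R^\circ$.
\end{Lemma}
\begin{proof}
The elements $x_t=1-t+tx$, $t\in[0,1]$, are invertible in $\hat R$, with bounded inverses. For rational $t$ there is $y\in R$ with $\|1-x_ty\|<1$, so $x_t\in R^\times$ by Lemma \ref{lem:norm}. For a fine rational subdivision of $[0,1]$, the successive quotients $x_{t'}/x_t$ have distance $<1$ from $1$. So they lie in $R^\circ$, and so does their product $x$.
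\end{proof}

Let $L=\Q(\sqrt{-d})\subset\mathbb C$ be an imaginary quadratic field in which $p$ does not split. Let $\mathbf T$ be its torus of elements of norm $1$, and let $\mathbf K$ be the maximal compact subgroup of $\mathbf T(\mathbf A)$. The group $\mathbf T(\Q)\cap\mathbf K$ consists of the roots of unity of $L$, as $p$ does not split. The group $\mathbf T(\Q)\mathbf K$ has finite index $h_0$ in $\mathbf T(\mathbf A)$, by finiteness of the class number. The \emph{spectrum} of $z\in\mathbf T(R)\subset R\otimes L$ is the compact set $\{\omega(z)\mid\omega\in\Omega\}\subset\mathbb C^\times$. Call $z$ \emph{admissible} if its spectrum misses some half-line starting at $0$.

\begin{Lemma}\label{lem:divisible}
There is $h\ge1$ such that for every admissible $z$ one has $z^h=z_0\zeta$, with $z_0\in\mathbf T(\Q)$, $\zeta\in\mathbf K$ and $\zeta_2=1$.
\end{Lemma}
\begin{proof}
We first show that $z\in\mathbf T(\Q)z_1^2$ for an admissible $z_1$. As $\mathbf T(\Q)$ is dense in the unit circle, we may assume that the spectrum of $z$ misses the negative real axis. Then Lemma \ref{lem:spectrum} applies to the norm $N(1+z)=2+z+z^{-1}$. Write it as $ry^2$. The element $u=(1+z)/y$ has norm $r$, and $z=u^2/r$. So $r$ is a local norm from $L$ at all $\ell\neq p$, and also at infinity. By Hilbert reciprocity and the Hasse norm theorem, $r=a\bar a$ with $a\in L^\times$. Then $z_1=u/a$ lies in $\mathbf T(R)$, and $z=(a/\bar a)z_1^2$. The spectrum of $z_1^2$ misses a half-line, hence so does that of $z_1$.

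Iterating, we get $z^{h_0}\in\mathbf T(\Q)\mathbf K^{2^n}$ for all $n$. Write $z^{h_0}=z_0\zeta$ with $z_0\in\mathbf T(\Q)$ and $\zeta\in\mathbf K$. Up to roots of unity of $L$, the component $\zeta_2$ is a $2^n$-th power in $\mathbf K_2$ for every $n$. But $\mathbf K_2$ is the product of $\Z_2$ and a finite group, so $\zeta_2$ lies in that finite group. Multiply $h_0$ by its order.
\end{proof}

Now let $x\in R$. For rational $\lambda$ of small absolute value,
\[z(\lambda):=\frac{1+\lambda x\sqrt{-d}}{1-\lambda x\sqrt{-d}}\]
is an admissible element of $\mathbf T(R)$. By Lemma \ref{lem:divisible}, the rational function $z(\lambda)_2^h+z(\lambda)_2^{-h}\in\Q_2(\lambda)$ takes rational values at infinitely many rational points. So it lies in $\Q(\lambda)$. Its denominator in lowest terms is $(1+dx_2^2\lambda^2)^h$, whence $x_2^2\in\Q$. The same holds for $x+1$, so $x_2\in\Q$.

Subtracting a rational number, we may assume $x_2=0$. Suppose that $x_\ell\ne0$ for some $\ell$. Choose $d$ such that $\ell$ splits in $L$ and $p$ does not. As $z(\lambda)_2=1$, the element $z_0$ in Lemma \ref{lem:divisible} equals $1$. So $z(\lambda)_\ell$ is a unit for all small $\lambda$. But by weak approximation we can choose a small $\lambda$ with $\lambda x_\ell\sqrt{-d}$ close to $1$ in $\Q_\ell$, and then $z(\lambda)_\ell$ is not a unit. Hence $x=0$, and $R=\Q$.\qed

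\section{Proof of Theorem \ref{thm:loops}}\label{sec:loops}
In this section we no longer enlarge $q$ tacitly.

\begin{Lemma}\label{lem:rationalcase}
Let $Y/\F_q$ be smooth and geometrically connected. Let $(V_\ell)_\ell$ be geometrically irreducible lisse sheaves on $Y$, pure of weight $0$, with rational traces independent of $\ell$. Assume that the trace at some $s'\in Y(\F_q)$ is nonzero. Then for every constant chain from $s$ to $\Fr(s)$, the number $\tr\Phi(V_\ell)$ is rational and independent of $\ell$.
\end{Lemma}
\begin{proof}
Let $s_0,\dots,s_a$ and $C_1,\dots,C_a$ be the chain. We may assume $a\ge1$. As its traces are real, $V$ is self-dual, with a symmetric or an alternating form. In both cases $(V\boxtimes V^\vee)^{\boxtimes(a+1)}$ is a system on $(Y^2)^{a+1}$. We regard the stalk of $V\boxtimes V^\vee$ at $(y,y')$ as $\operatorname{Hom}(V_{y'},V_y)$. Let $A$ be the product of the graph of $\Fr$ and of $a$ diagonals. The sections over $A$ form a line, spanned by the tensor product of the Frobenius structure and of $a$ identities. Put
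\begin{align*}
x_0&=\big((s_0,s_a),(s_1,s_1),\dots,(s_{a-1},s_{a-1}),(s',s')\big),\\
x_1&=\big((s',s'),(s_1,s_1),\dots,(s_a,s_a)\big).
\end{align*}
Let $C=C_1\times\dots\times C_a$ move the first entries $s_0,\dots,s_{a-1}$ of $x_0$ to $s_1,\dots,s_a$. The resulting point differs from $x_1$ by a permutation of the first entries and a permutation of the second entries. Remark \ref{rem:bigon}(c) gives a bigon. By Remark \ref{rem:bigon}(a), its value is
\[\tr\Phi(V)\cdot\tr(\Frob_{s'}^{-1}\mid V)\big/(\operatorname{rank}V)^{a+1}.\]
This is adelic, because $\Phi(V_\ell)$ and $\Frob_{s'}$ lie in the compact image of $\pi_1(Y)$. The second factor is rational, nonzero and independent of $\ell$. Now apply Theorem \ref{thm:rational}.
\end{proof}

We prove Theorem \ref{thm:loops} first for $\cF$ geometrically irreducible, $Y$ geometrically connected and $n\ge1$. Replacing $q$ by $q^n$, we may assume $n=1$. Passing through a third prime, we may assume $\ell'\ne\ell$. Concatenating the chain with its translates under $\Fr$ shows that $\Phi^j$ comes from a constant chain from $s$ to $\Fr^j(s)$.

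For each prime $\lambda\ne p$ choose an embedding $\iota_\lambda:\Qb\to\Qb_\lambda$, with $\iota_\ell$ the inclusion and $\iota_{\ell'}=\sigma$. For $\alpha\in\Gal(\Qb/\Q)$, let $\cF^\alpha=(\cF^\alpha_\lambda)_\lambda$ be the family of $\iota_\lambda\alpha$-companions of $\cF$, and put $\cG^\alpha:=\cF^\alpha\boxtimes(\cF^\alpha)^\vee$. These sheaves are geometrically irreducible. If $\cG^\alpha$ and $\cG^\beta$ are geometrically isomorphic, then $\cF^\alpha$ and $\cF^\beta$ differ by a constant twist. This twist cancels in $\cG^\alpha$, so $\alpha$ and $\beta$ agree on the trace field of $\cF\boxtimes\cF^\vee$. Let $\Gamma$ be the Galois group of the normal closure of this field. Lift its elements to $\Gal(\Qb/\Q)$, lifting $1$ to $1$.

For $\tau\in\Gamma$, let $\mathcal P^\tau$ be the external product of the $\cG^{\tau\alpha}$, $\alpha\in\Gamma$, on $(Y^2)^\Gamma$. The $\mathcal P^\tau$ are geometrically irreducible and pairwise not geometrically isomorphic. The action of $\Gamma$ on the factors permutes them simply transitively. So the direct image $V$ of $\mathcal P^1$ along
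\[(Y^2)^\Gamma\times E_\Gamma\to\big((Y^2)^\Gamma\times E_\Gamma\big)/\Gamma\]
is geometrically irreducible, and pulls back to $\bigoplus_\tau\mathcal P^\tau$. Each trace of $V$ is zero or a sum over all conjugates under $\Gamma$. Thus it is rational and independent of $\lambda$.

Let $j$ be large. Put the chain of $\Phi^j$ in the first factor $Y$ of the component indexed by $1$. Fix the other coordinates at $\F_{q^j}$-points $y$ of $Y\times(Y^2)^{\Gamma\setminus\{1\}}$ and $e$ of $E_\Gamma$. By \ref{F2}, this gives a constant chain for $V$, and $V$ has a nonzero trace over $\F_{q^j}$. Lemma \ref{lem:rationalcase}, applied over $\F_{q^j}$, shows that
\[\sum_{\tau\in\Gamma}\tr\big(\Phi(\cF^\tau_\lambda)^j\big)\,\iota_\lambda\theta_\tau(y)\]
is rational and independent of $\lambda$. Here $\theta_\tau(y)\in\Qb$, and $\iota_\lambda\theta_\tau$ is the trace function of the external product of $(\cF_\lambda^\tau)^\vee$ and the $\cG_\lambda^{\tau\alpha}$, $\alpha\neq1$. These products are again geometrically irreducible and pairwise not geometrically isomorphic. By \ref{F2}, the functions $\theta_\tau$ on the $\F_{q^j}$-points are nearly orthonormal, hence linearly independent. Solving the linear equations, we find $\tr(\Phi(\cF^1_\lambda)^j)=\iota_\lambda(a_j)$ with $a_j\in\Qb$ independent of $\lambda$. The traces of all large powers of an automorphism determine its eigenvalues. This proves the theorem in the present case.

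In general it suffices to compare traces, as powers of $\Phi$ again come from chains. If $n\ge1$, pass to $\F_{q^n}$ and to the component of $Y$ which contains the chain. There $\cF$ is a direct sum of irreducible sheaves with determinant of finite order. A summand which is not geometrically irreducible is induced from an extension of the constant field. It contributes $0$ to the trace, and so does its companion. The other summands were treated above.

If $n=0$, let $\varphi$ be the Frobenius at $s$ over a finite field over which $s$ is rational. For $j\geq1$, the automorphism $\varphi^j\Phi$ comes from a chain of positive degree. By the Cayley--Hamilton theorem, $1$ is a linear combination of positive powers of $\varphi$, with algebraic coefficients which correspond under $\sigma$. This gives the assertion for $\tr\Phi$.\qed

\section{Deligne's conjecture}\label{sec:deligne}
We return to the notation of the introduction. Both theorems are local on $X$, so we may assume $X$ affine.

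By \cite[Thm.~5.13]{dJ} there are a smooth connected variety $Y$ with an action of a finite group $G$, and a projective alteration $X_1:=Y/G\to X$ which is generically radicial. By \cite[Cor.~0.3]{Zhe}, the pullback of $\cF$ to $X_1$ has a lisse $\sigma$-companion $\cF_1'$. As $X$ is normal, $X_1\to X$ has geometrically connected fibers, and it is a universal homeomorphism over an open set $O\subset U$ whose complement in $X$ has codimension $\ge2$. Over $O$, the sheaves $\cF'$ and $\cF_1'$ are isomorphic by Chebotarev's theorem.

Fix a closed point $x$ of degree $d$ and a point of $X(k)$ over it. Let $Z\subset X_{1,k}$ be the fiber over this point, and let $s\in Z(k)$. Put $X_1^h:=X_1\times_X\Spec\cO^h_{X,x}$. By normality, $\pi_1(O\times_X\Spec\cO^h_{X,x})$ surjects onto both $\pi_1(U_x)$ and $\pi_1(X_1^h)$. By proper base change, the latter group is the fundamental group of the fiber $X_{1,x}$. Hence the elements of $\pi_1(U_x)$ over $\Frob_x^n$ act on $\cF'$ through the same set of automorphisms as the elements of $\pi_1(X_{1,x},s)$ over $\Frob_x^n$ act on $\cF'_1$. In particular, $I_x$ acts through the monodromy group $\Pi$ of $\cF_1'|_Z$.

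The sheaf $\cF$ is constant on $Z$. By \ref{F2}, $\cF_1'$ is constant on every smooth curve mapping to $Z$, so every chain of curves in $Z$ is a constant chain. The transports along closed chains at $s$ are dense in $\Pi$. Indeed, any two points of a connected finite \'etale covering of $Z$ are joined by a chain of curves.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $n\geq0$. By density and continuity, it suffices to treat the automorphisms $\Phi(\cF_1')$ attached to chains in $Z$ from $s$ to $\Fr^{dn}(s)$. For such a chain, $\Phi(\cF)$ is the action of $\Frob_x^n$.

The variety $Y':=(Y\times E_G)/G$ is smooth and connected. The map $Y'\to X_1$ has geometrically irreducible fibers, and $\cF$ remains irreducible on $Y'$. Each curve of the chain lifts to $Y'$ after a finite covering. Join the ends of the lifts by curves in the fibers of $Y'\to X_1$. This gives a constant chain in $Y'$ from a point $s'$ over $s$ to $\Fr^{dn}(s')$, which defines the same automorphisms $\Phi(\cF)$ and $\Phi(\cF_1')$. Now apply Theorem \ref{thm:loops} on $Y'$.
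\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deligne}]
It suffices to show that $\Pi=1$ at every singular closed point $x$. Then $\cF'$ extends to a lisse sheaf on $X$, and Theorem \ref{thm:main} shows that the extension is a $\sigma$-companion. We know that $\Pi$ is unipotent.

Assume (b). A closed chain at $s$ is defined over a finite field, so its transport commutes with the Frobenius at $s$ over that field. This Frobenius has distinct eigenvalues on $\cF'_1$. So the transport is semisimple, hence trivial, and $\Pi=1$.

Assume (a), and suppose $\Pi\ne1$. A nontrivial compact unipotent group surjects onto $\Z_{\ell'}$. This gives a nonzero class in $H^1(Z,\Z_{\ell'})$. The class vanishes on the normalization $\tilde Z$ of $Z$, since $\cF'_1$ is constant on each component of $\tilde Z$ by \ref{F2}. Let $\mathcal S$ be the simplicial set of connected components of the \v Cech nerve of $\tilde Z\to Z$. It is finite in each degree. By descent along finite surjections \cite[IX, Thm.~4.7]{SGA1}, for every finite abelian group $M$ we have
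\[\ker\big(H^1(Z,M)\to H^1(\tilde Z,M)\big)=H^1(\mathcal S,M).\]
So $H^1(\mathcal S,\Z_{\ell'})\neq0$, and therefore $H^1(\mathcal S,\Z)\ne0$. Thus $Z$ has a connected $\Z/n$-covering for every prime $n$. This covering extends to the base change of $X_1$ to the strict henselization at $x$, and it remains connected over $O$. By purity of the branch locus it extends from $O$ to $U$. So $I_x$ has a quotient $\Z/n$ for every prime $n$, contrary to (a).

Finally assume that $X$ satisfies $R_2$ and $S_3$. Let $\cO$ be the strict henselization at $x$, and let $U'\subset\Spec\cO$ be the inverse image of $U$. The depth along the complement of $U'$ is at least $3$, so $H^0(U',\cO_{U'})=\cO$ and $H^1(U',\cO_{U'})=0$. The Artin--Schreier sequence gives $H^1(U',\Z/p)=0$. So (a) holds with $n=p$.
\end{proof}

\section{Comments}\label{sec:comments}
For odd $p$, what remains of Deligne's conjecture is to show that the unipotent group $\Pi$ is trivial. By Theorem \ref{thm:deligne}, a counterexample needs a point at which $I_x$ has cyclic quotients of every prime order, and at which a power of Frobenius has a repeated eigenvalue. It would be enough to know that, for a pure sheaf on a smooth variety, the transport along a closed constant chain is semisimple. For a polarized variation of Hodge structure the analogous transport preserves the Hodge metric, so it is semisimple. Our method computes only traces and determinants, and these do not distinguish a unipotent automorphism from the identity.

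\medskip

The hypothesis $p\ne2$ is used twice. The double coverings of Section \ref{sec:twists} are Kummer coverings, and Section \ref{sec:rational} needs a $2$-adic realization in order to turn infinite $2$-divisibility into an equality. For $p=2$ it would be natural to try Artin--Schreier coverings and crystalline companions instead. We have not done this.

\end{document}
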